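\documentclass[11pt]{article}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{theoreme}{Th\'eor\`eme}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}\newcommand{\SL}{\mathbf{SL}}\newcommand{\N}{\mathrm{N}}
\newcommand{\OO}{\mathcal{O}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\ga}{\mathfrak{a}}\newcommand{\gb}{\mathfrak{b}}\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gd}{\mathfrak{d}}\newcommand{\gk}{\mathfrak{k}}\newcommand{\gf}{\mathfrak{f}}
\newcommand{\gl}{\mathfrak{l}}\newcommand{\gn}{\mathfrak{n}}\newcommand{\gp}{\mathfrak{p}}
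\newcommand{\gq}{\mathfrak{q}}\newcommand{\gs}{\mathfrak{s}}\newcommand{\gt}{\mathfrak{t}}
\newcommand{\gP}{\mathfrak{P}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\nrd}{nrd}

\title{Infinitely many non-abelian simple groups\\ in Galois extensions of $\Q$ ramified at 2 only}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F_n$ be the maximal real subfield of $\Q(\zeta_{2^{n+2}})$. We show that, for every large $n$, the field $F_n$ has an $\SL_2(\F_{2^r})$-extension unramified outside $2$, with $r\ge n$. So infinitely many non-abelian simple groups are composition factors of Galois groups over $\Q$ ramified at $2$ only. The Galois closures we obtain have root discriminant $<2^{n+3}$. The proof uses the recent zero-free half-plane for Hecke $L$-functions of finite order.
\end{abstract}

{\selectlanguage{french}
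\section*{\bf Version fran\c{c}aise abr\'eg\'ee}
Soit $F_n$ le sous-corps r\'eel maximal de $\Q(\zeta_{2^{n+2}})$. Par un calcul sur machine, Demb\'el\'e~\cite{dem} a obtenu des $\SL_2(\F_{2^8})$-extensions de $F_3$ non ramifi\'ees en dehors de $2$. Nous traitons tous les \'etages assez \'elev\'es de la tour.

\begin{theoreme} Pour tout $n$ assez grand, il existe un entier $r\ge n$ et une $\SL_2(\F_{2^r})$-extension de $F_n$ non ramifi\'ee en dehors de $2$.
\end{theoreme}

\noindent Le groupe de Galois de l'extension maximale de $\Q$ non ramifi\'ee en dehors de $2$ n'est donc pas virtuellement pror\'esoluble. La preuve combine la formule des traces modulo $2$, la g\'eom\'etrie des nombres et le demi-plan sans z\'eros de~\cite{openai}.
}

\section{\bf Introduction}
Let $G_{\{2\}}$ be the Galois group of the maximal extension of $\Q$ unramified outside $2$. (Ramification at infinite places is always allowed.) The aim of this paper is to show that $G_{\{2\}}$ has infinitely many non-isomorphic non-abelian simple composition factors. This is a strong form of the case $p=2$ of a conjecture of Gross~\cite{gross}.

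\begin{conj} Every prime $p$ is the only ramified prime of some non-solvable Galois number field.
\end{conj}

For $p\ge 11$, such fields come from Serre's work on modular forms of level one. Demb\'el\'e~\cite{dem} settled the case $p=2$. He computed the mod $2$ Hilbert modular forms of level $1$ and weight $2$ over $F_3=\Q(\zeta_{32})^+$, and obtained the Galois group $\SL_2(\F_{2^8})^2\cdot 8$. The primes $3$ and $5$ were treated by Demb\'el\'e, Greenberg and Voight~\cite{dgv}, and the prime $7$ by Dieulefait~\cite{dieu}. These constructions for small $p$ start from tables of Hecke eigenvalues, and each yields finitely many simple groups. As far as we know, it had not been excluded that $G_{\{2\}}$ has a prosolvable open subgroup.

The number of forms over $F_n$ grows quickly with $n$, but their reductions mod $2$ might almost all be dihedral; see~\cite{dem2} for a space of forms over $F_3$ in which they all are. The field $F_n$ has $2^{2^n+1}-1$ quadratic extensions unramified outside $2$, and little is known about their class groups. However, an eigenform cannot be dihedral mod $2$ if its eigenvalue at the prime above $2$ reduces to neither $0$ nor $1$, as happens in~\cite{dem}. (Over $\Q$, the link between this eigenvalue and dihedral representations is studied in~\cite{km}.) We force such eigenvalues by finding a Hecke operator for which Eichler's trace formula consists of one odd class number and one harmless term.

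Finding this operator is a mixing problem in an Arakelov ray class group. The usual treatment of such problems assumes the Riemann hypothesis for Hecke characters of infinite order~\cite{bdpw}. We avoid that hypothesis by using the reverse Minkowski theorem of Regev and Stephens-Davidowitz~\cite{rs}, Selberg's sieve, and the action of $\Gal(F_n/\Q)$. This action gives a spectral gap by a multiplicity argument in the style of Sarnak and Xue~\cite{sx}. For quadratic characters we need the following recent result.

\begin{thm}[OpenAI {\cite[Theorem 1.2]{openai}}]\label{strip} Let $k$ be a cyclotomic field containing the $12$th roots of unity. No Hecke $L$-function of a finite-order character of $k$ has a zero with $\mathrm{Re}(s)>1-10^{-6}$.
\end{thm}

\noindent This theorem is at present in preprint form; see also Liu~\cite{liu} for general number fields. We use it only in Lemma~\ref{primes}, and all our other inputs are published. The method does not give an explicit starting value of $n$, and it does not let us prescribe $r$. It also leaves open whether every finite group is a subquotient of $G_{\{2\}}$.

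\section{\bf Non-solvable extensions in the cyclotomic $\Z_2$-tower}\label{sec:main}
Let $n\ge1$ and $d=2^n$, and let $\zeta$ be a primitive $4d$-th root of unity. The field $F=F_n$ is generated by $\pi=\zeta+\zeta^{-1}$. It is cyclic of degree $d$, with discriminant $\Delta=(2d)^d/2$. Let $\OO$ be its ring of integers and $\gp=(\pi)$, so that $\gp^d=(2)$. An ideal is \emph{odd} if it is prime to $\gp$. We write $y_v$ for the image of $y\in F$ at a real place $v$.

By Weber's theorem, the narrow class number $h$ of $F$ is odd. So $h$ is also the class number, every totally positive unit is a square, and every quadratic extension of $F$ ramifies at some finite prime.

We call a nonzero ideal $\gt\subset\OO$ \emph{good} if the only $y\in\gt^{-1}$ with $|y_v|\le 1.1$ for all $v$ are $0$ and $\pm1$. This is a variant of the notion of reduced ideal~\cite{schoof}. We prove the following in Section~\ref{sec:x}.

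\begin{prop}\label{element} For every large $n$, there is $x\in F$ such that
$$0<x_v\le 1/5\ \text{ for all } v,\qquad x\equiv-1 \bmod 64\OO_\gp,\qquad (x)=\gq\,\gs^2\gt^{-2}.$$
Here $\gq,\gs,\gt$ are pairwise coprime odd integral ideals, $\gq$ is prime, and $\gt$ is good.
\end{prop}

\begin{thm}\label{main} For every large $n$, the Hilbert cusp forms of level $1$ and parallel weight $2$ over $F_n$ give at least $2^n$ non-isomorphic representations $\Gal(\overline{F}_n/F_n)\to\SL_2(\overline{\F}_2)$ with non-solvable image. One of them cuts out an $\SL_2(\F_{2^r})$-extension $E$ of $F_n$, unramified outside $2$, with $r\ge n$.
\end{thm}

\begin{proof} \emph{Step 1: the trace formula.} Since $d$ is even, there is a totally definite quaternion algebra $B$ over $F$ that is split at every finite prime. Let $\cR$ be a maximal order, and let $M$ be the module of $\Z$-valued functions on the finite set
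$$X=B^\times\backslash\widehat B^\times/\widehat F^\times\widehat\cR^\times.$$
For an integral ideal $\ga$, let $\widehat\cR(\ga)$ be the set of elements of $\widehat\cR$ whose reduced norm generates $\ga$. The Hecke operator $T(\ga)$ on $M$ is the sum of the right translations by $\widehat\cR(\ga)/\widehat\cR^\times$. These operators are simultaneously diagonalisable, and multiplicative on coprime ideals. We have $T(\gp^{i+1})=T(\gp)T(\gp^i)-2T(\gp^{i-1})$, and so $T(\gp^i)\equiv T(\gp)^i\bmod 2$.

Take $x,\gq,\gs,\gt$ from Proposition~\ref{element}. Let $m\in\gt^{-2}$ be totally positive and not a square. Eichler's trace formula takes the form
\begin{equation}\label{trace}
\Tr T(m\gt^2)=\sum_y c(y,m),\qquad
c(y,m)=\frac{h_L}{2h\,w_L}\sum_{\gf\mid\gf_y}\N\gf\prod_{\gl\mid\gf}\Big(1-\frac{\chi_L(\gl)}{\N\gl}\Big).
\end{equation}
Here $y$ runs over the elements of $\gt^{-1}$ with $4m-y^2$ totally positive. The field $L=F(\sqrt{y^2-4m})$ has class number $h_L$ and quadratic character $\chi_L$. Also $w_L=[\OO_L^\times:\OO^\times]$, and $\gf_y$ is defined by $(y^2-4m)\gt^2=\gf_y^2\,d_{L/F}$.

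Powers of $2$ matter here, so we recall the derivation. Let $g_i$ represent $X$, and put $\cR_i=B\cap g_i\widehat\cR g_i^{-1}$. The $i$-th diagonal entry of $T(\ga)$ is $n_i(\ga)/n_i(\OO)$, where $n_i(\ga)$ counts the $\gamma\in B^\times/F^\times$ with $g_i^{-1}\gamma g_i\in\widehat F^\times\widehat\cR(\ga)$. Such a $\gamma$ lies in $\gc\cR_i$, for the fractional ideal $\gc$ with $(\nrd\gamma)=\gc^2\ga$. If $\ga=m\gt^2$, then $\gc\gt$ is principal, as $h$ is odd. Totally positive units being squares, we can scale $\gamma$, uniquely up to sign, so that $\gc=\gt^{-1}$ and $\nrd\gamma=m$. Similarly $n_i(\OO)=w_i:=[\cR_i^\times:\OO^\times]$. Hence
$$\Tr T(m\gt^2)=\sum_i\frac{\#\{\gamma\in\gt^{-1}\cR_i:\nrd\gamma=m\}}{2w_i}.$$
No such $\gamma$ is central. Those of trace $y$ correspond to the embeddings into $\cR_i$ of the order $\OO+\gt\gamma$ of $L$, whose conductor is $\gf_y$.

Each embedding is optimal for exactly one order $\OO_\gf$, of conductor $\gf\mid\gf_y$. Its $\cR_i^\times$-conjugacy class has $w_i/[\OO_\gf^\times:\OO^\times]$ elements. All local embedding numbers are $1$. So the number of conjugacy classes of optimal embeddings, summed over the right ideal classes of $\cR$, is the class number $h(\OO_\gf)$ \cite[Chap.~III, Th\'eor\`eme 5.11]{vig}. The class group of $F$ has odd order, so it acts freely on these ideal classes, and the quotient is $X$. Thus $y$ contributes $(2h)^{-1}\sum_\gf h(\OO_\gf)/[\OO_\gf^\times:\OO^\times]$. The class number formula for orders gives~\eqref{trace}.

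\medskip
\emph{Step 2: isolating one class number.} Now put $m=(1+x)/4$. Then $m\gt^2=\gp^k\gn$, with $\gn$ odd and integral, and $k\ge4d$. If $m$ were a square, then $2\sqrt m\in\gt^{-1}$ would have all its absolute values in $(1,1.1]$. As $\gt$ is good, $m$ is not a square. So~\eqref{trace} applies to $m_j=m\pi^{-2j}$ for $0\le j\le 2d$. Put $t_j=\Tr T(\gp^{k-2j}\gn)$.

If $y$ occurs in the formula for $m_j$, then $y\pi^j\in\gt^{-1}$ and $|(y\pi^j)_v|<\sqrt{1+x_v}<1.1$. Hence $y\pi^j\in\{0,\pm1\}$. Since $y$ is integral at $\gp$, only $y=0$ occurs for $j\ge1$. For $j=0$ the terms are $y=0,\pm1$.

For $y=0$, the field $L=F(\sqrt{-m})$ and the odd part of $\gf_y$ do not depend on $j$. The exponent of $\gp$ in $\gf_y$ is $e-j$ for some $e$, so the factor at $\gp$ of the sum over $\gf$ is $1+(2-\chi_L(\gp))(2^{e-j}-1)$. Therefore $c(0,m_j)=A+2^{-j}A'$, with $A,A'\in\Q$ independent of $j$. This gives
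\begin{equation}\label{diff}
t_0-2t_1=-A+2c(1,m),\qquad t_j-2t_{j+1}=-A\quad(1\le j\le 2d-1).
\end{equation}
In particular, $A$ and $2c(1,m)$ are integers.

We claim that $2c(1,m)$ is odd. Here $L=F(\sqrt{-x})$, and $\gp$ splits in $L$. So $d_{L/F}=\gq$ and $\gf_1=\gs$. Every term with $\gf\ne\OO$ is even, since it has a factor $\N\gl\pm1$ with $\gl$ odd. The norm of a unit of $L$ is the square of a unit of $F$, so $\OO_L^\times$ is generated by $\OO^\times$ and roots of unity. As $\sqrt{-1}\notin L$, the index $w_L$ is odd.

Finally, exactly $d+1$ places ramify in $L/F$, and the units of $F$ that are norms from $L$ are exactly the squares. By Chevalley's formula, the number of ideal classes of $L$ fixed by $\Gal(L/F)$ is $h\cdot2^{d}/2^d=h$. It is congruent to $h_L$ mod $2$, so $h_L$ is odd. This proves the claim, and~\eqref{diff} yields
\begin{equation}\label{parity}
t_0\not\equiv t_1\equiv t_2\equiv\dots\equiv t_{2d-1}\pmod 2.
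\end{equation}

\medskip
\emph{Step 3: the eigenvalues of $T(\gp)$.} Fix a prime of $\overline\Q$ above $2$. Let $f$ run over an eigenbasis of $M\otimes\overline\Q$, and let $a_\ga(f)\in\overline\F_2$ be the reduction of its $T(\ga)$-eigenvalue. Let $\mathcal A$ be the set of values of $a_\gp(f)$ other than $0$ and $1$. For $j\le 2d-1$ we have $t_j=\sum_f a_\gp(f)^{k-2j}a_\gn(f)$ in $\overline\F_2$, and the exponent is positive. So there are $c_a\in\overline\F_2$ with
$$t_j-t_{j+1}=\sum_{a\in\mathcal A}c_a\,a^{-2j}\qquad(0\le j\le 2d-2).$$
By~\eqref{parity}, this vanishes for $1\le j\le 2d-2$ but not for $j=0$. The Vandermonde determinant then shows that $\#\mathcal A\ge 2d-1$.

Hence $a+a^{-1}$ takes at least $d=2^n$ values on $\mathcal A$, all nonzero. Fewer than $2^n$ nonzero elements of $\overline\F_2$ have degree $<n$. So one of these values has degree $\ge n$ over $\F_2$.

\medskip
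\emph{Step 4: the Galois representations.} Let $a=a_\gp(f)\in\mathcal A$. Since $h$ is odd, the functions on $X$ that factor through the reduced norm are constant, and they have eigenvalue $3\equiv1$. So, by Jacquet--Langlands, $f$ corresponds to a Hilbert cusp form of level $1$, parallel weight $2$ and trivial character.

Let $\bar\rho:\Gal(\overline F/F)\to\SL_2(\overline\F_2)$ be the semisimplified reduction of its $2$-adic representation~\cite{wiles,taylor}. It is unramified outside $2$. As $a\neq0$, the form is ordinary at $\gp$. By Wiles~\cite[Theorem 2]{wiles} (see also~\cite{skinner}), we have
\begin{equation}\label{ord}
\bar\rho|D_\gp\sim\begin{pmatrix}\lambda^{-1}&*\\0&\lambda\end{pmatrix},\qquad \lambda\text{ unramified},\quad\lambda(\mathrm{Frob}_\gp)=a.
\end{equation}
By Dickson's classification, either $\bar\rho$ is reducible or dihedral, or its image is conjugate to $\SL_2(\F_{2^r})$ with $r\ge2$.

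In the first two cases, $\bar\rho$ becomes $\psi\oplus\psi^{-1}$ over an extension $F'/F$ of degree $\le2$ that is unramified outside $2$. The character $\psi$ has odd order. If $F'\ne F$, then $\gp$ ramifies in $F'$. So in both cases $F'$ has a single prime $\gP$ above $2$, its residue field is $\F_2$, and $\gP^2$ is principal. By~\eqref{ord}, $\psi$ is unramified at $\gP$ too. It is therefore a character of the class group of $F'$, with $\psi(\gP)=a^{\pm1}$. Thus $a^2=1$ and $a=1$, a contradiction.

So the image is $\SL_2(\F_{2^r})$ with $r\ge2$. The element $a+a^{-1}$ is the trace of every lift of $\mathrm{Frob}_\gp$. It is therefore determined by $\bar\rho$, and it lies in $\F_{2^r}$. Both assertions now follow from Step 3.
\end{proof}

\begin{cor}\label{cor} For every large $n$, there is a Galois extension $K$ of $\Q$, ramified at $2$ only, with group $\SL_2(\F_{2^r})^{b}\cdot 2^n$, where $r\ge n$ and $b\mid 2^n$. In particular, $G_{\{2\}}$ has infinitely many non-isomorphic non-abelian simple composition factors, and none of its open subgroups is prosolvable.
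\end{cor}

\begin{proof} Let $K$ be the Galois closure of $E$ over $\Q$. The group $\Gal(F/\Q)$ permutes the conjugates of $E$ transitively, so their number $b$ divides $2^n$. Distinct Galois extensions of $F$ with non-abelian simple groups are jointly linearly disjoint. So $\Gal(K/F)=\SL_2(\F_{2^r})^b$, and the quotient of $\Gal(K/\Q)$ by this subgroup is cyclic of order $2^n$. A prosolvable open subgroup would contain a normal open one, whose index would bound the order of every non-abelian composition factor.
\end{proof}

\section{\bf The construction of the element $x$}\label{sec:x}
In this section, we prove Proposition~\ref{element}. All estimates are for $n\to\infty$, and implied constants do not depend on $n$. Since $\log\Delta\sim d\log d$, any factor $e^{O(d)}$ is $\Delta^{o(1)}$.

\subsection{Most ideals are good}
Let $\kappa$ be the residue of $\zeta_F$ at $1$. Put $\sigma_0=1+1/\log\Delta$ and $z=\Delta^{0.001}$.

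\begin{lem}\label{zeta}
\begin{enumerate}
\item[(a)] For fixed $0<\alpha<\beta$, the sum of $1/\N\gl$ over the primes with $\Delta^\alpha<\N\gl\le\Delta^\beta$ tends to $\log(\beta/\alpha)$.
\item[(b)] Both $\log\kappa$ and $\log\zeta_F(\sigma_0)$ are $O(\sqrt d)$. The number of ideals of norm $\le Y$ is at most $Y^{\sigma_0}\zeta_F(\sigma_0)$, which is at most $Ye^{o(d)}$ if $Y\le\Delta$.
\item[(c)] $\sum_{\N\ga\le z}1/\N\ga\gg\kappa\log\Delta$.
\end{enumerate}
\end{lem}

\begin{proof} Write $-\zeta_F'/\zeta_F(s)=\sum\Lambda_F(l)l^{-s}$. Then $\Lambda_F(l)=d\Lambda(l)$ if $l\equiv\pm1\bmod 4d$, $\Lambda_F(l)=\Lambda(l)$ if $l$ is even, and $\Lambda_F(l)=0$ otherwise. For $Y\ge Y_0=\exp(d^{1/4})$, the Siegel--Walfisz theorem gives $\sum_{l\le Y}\Lambda_F(l)=Y+O(Y/\log^2Y)$. This implies (a).

Trivially, $\sum_{l\le Y_0}\Lambda_F(l)/l\ll\log^2Y_0=\sqrt d$. By partial summation, $-\zeta_F'/\zeta_F(\sigma)=(\sigma-1)^{-1}+O(\sqrt d)$ for $1<\sigma\le2$. Hence
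$$(\sigma-1)\zeta_F(\sigma)=\kappa\exp\big(O((\sigma-1)\sqrt d)\big).$$
As $1\le\zeta_F(2)\ll1$, we get (b). Finally, with $\eta=1/\log z$, the sum in (c) is at least
$$\zeta_F(1+2\eta)-z^{-\eta}\zeta_F(1+\eta)=(1/2-1/e+o(1))\,\kappa\log z.\qedhere$$
\end{proof}

\begin{lem}\label{box} Let $\ga$ be a fractional ideal, and let $b_v>0$ satisfy $\prod_vb_v\le\Delta^{0.499}\,\N\ga$. Then the number of $y\in\ga$ with $|y_v|\le b_v$ for all $v$ is at most $e^{o(d)}$, uniformly in $\ga$ and $(b_v)$.
\end{lem}

\begin{proof} The reverse Minkowski theorem~\cite[Theorem 1.2]{rs} states the following. If every sublattice of a lattice $\Lambda\subset\R^N$ has determinant $\ge1$, then $\sum_{y\in\Lambda}\exp(-\pi t^2\|y\|^2)\le3/2$ for $t=10(\log N+2)$. (Here $\pi=3.14\ldots$) So such a lattice has at most $\frac32\exp(O(\varrho^2\log^2N))$ vectors of length $\le\varrho$.

Extend each $v$ to $\Q(\zeta)$, and let $\Lambda$ be the image of $\ga\Z[\zeta]$ in $\mathbb C^d$ under $y\mapsto(y_v/b_v)$. Put $\varrho=(\prod b_v/\N\ga)^{1/d}\le(2d)^{0.499}$. The discriminant of $\Q(\zeta)$ is $(2d)^{2d}$, so $\det\Lambda=(\sqrt d/\varrho)^{2d}$.

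Among the nonzero sublattices of $\Lambda$ that minimise $\det^{1/\mathrm{rank}}$, there is a unique maximal one~\cite{grayson}. It is stable under the isometry $\zeta$, so it is a $\Z[\zeta]$-module and has full rank. Therefore every sublattice of $(\varrho/\sqrt d)\Lambda$ has determinant $\ge1$. The elements to be counted have length $\le\varrho$ in this lattice, and $\varrho^2\log^2(2d)=o(d)$.
\end{proof}

\begin{lem}\label{good} For large $n$ and $Y\le\Delta^{0.49}$, at most $Ye^{-d/4}$ ideals of norm $\le Y$ are not good.
\end{lem}

\begin{proof} Let $\gt$ be such an ideal, and take $y\in\gt^{-1}\setminus\{0,\pm1\}$ with all $|y_v|\le1.1$. On $[-1.1,1.1]$ we have $|u^3-u|\le0.385<e^{-0.9}$. So some $w\in\{y,y-1,y+1\}$ has $0<|\N w|\le e^{-0.3d}$. Define the integer $j$ by $e^{-j-1}<|\N w|\le e^{-j}$; then $j\ge0.3d-1$.

The ideal $\gb=w\gt$ is integral, of norm $\le Ye^{-j}$. Moreover $w^{-1}\in\gb^{-1}$, and the pair $(\gb,w)$ determines $\gt$. For a given $j$, there are at most $Ye^{-j+o(d)}$ choices of $\gb$, by Lemma~\ref{zeta}(b).

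It remains to count the $w$ for given $j$ and $\gb$. Let $Q=\Delta^{0.005/d}$, which tends to infinity. Since $|w_v|\le3$, there are integers $k_v\ge0$ with $Q^{k_v}\le3/|w_v|<Q^{k_v+1}$. Then $Q^{\sum k_v}\le3^de^{j+1}$. As $d=O(j)$, this gives $\sum k_v=o(j)$, and so there are $e^{o(j)}$ possible vectors $(k_v)$.

For each of them, $w^{-1}$ lies in the box with $b_v=Q^{k_v+1}/3$, and $\N\gb\prod b_v\le eQ^dY\le\Delta^{0.499}$. Lemma~\ref{box}, applied to $\gb^{-1}$, leaves $e^{o(d)}$ choices of $w$. The total is at most $Y\sum_{j\ge0.3d-1}e^{-j+o(j)}\le Ye^{-d/4}$.
\end{proof}

\subsection{Mixing in the Arakelov ray class group}
Let $J$ be the group of odd fractional ideals, and put
$$\cC=\big(J\times(\R^\times)^d\big)\big/\{((\alpha),\alpha):\alpha\in F^\times,\ \alpha\equiv1\bmod64\OO_\gp\},\qquad\cG=\cC/\R_{>0},$$
where $\R_{>0}$ is embedded diagonally. Thus $\cC$ is the id\`ele class group of $F$ modulo $(1+64\OO_\gp)\prod_{\gl\ne\gp}\OO_\gl^\times$, and $\cG$ is compact. In either group, we write $[\ga]$ and $\langle u\rangle$ for the classes of $(\ga,1)$ and $(\OO,u)$. For $c=(\gb,w)\in\cC$, put $|c|=\N\gb/|\N w|$, where $\N w=\prod w_v$.

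Let $dc$ be the measure on $\cC$ induced by the counting measure on $J$ and by $dw/|\N w|$. Let $dg$ be the Haar probability measure on $\cG$. The group $\cC$ is a covering of degree $64^d/2$ of the analogous group $\cC_0$, defined with all fractional ideals and all $\alpha\in F^\times$. Identify $\cC$ with $\cG\times\R_{>0}$ by means of $N=|c|$. The analytic class number formula then gives
\begin{equation}\label{volume}
dc=V\,dg\,\frac{dN}{N},\qquad V=\tfrac12\,64^d\kappa\sqrt\Delta=\Delta^{1/2+o(1)}.
\end{equation}

Fix a smooth probability density $W_0$ on $\R$ supported in $[1,2]$, and put $W(u)=\prod_vW_0(u_v)$. Let $\phi$ be the image of $W(u)\,du$ under $u\mapsto\langle u\rangle$. We regard a function $\nu$ on $J$ as the measure $\sum\nu(\ga)\delta_{[\ga]}$.

\begin{lem}\label{sieve} Let $\nu$ be supported on integral ideals $\ga$ with $\Delta^{0.55}\le\N\ga\le\Delta$ and with no prime factor of norm $\le z$. Assume that $0\le\nu(\ga)\ll1/\N\ga$. Then, for large $n$, the density of $\nu*\phi$ on $\cG$ is bounded by $O(1)$ plus a function of $L^2$-norm $\le\Delta^{-0.01}$. In particular,
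$$\sum_{\chi\in\widehat\cG}|\widehat\nu(\chi)\widehat\phi(\chi)|^2=O(1).$$
\end{lem}

\begin{proof} We first work on $\cC$, with the measure $\sum_\ga\N\ga^{-1}\delta_{[\ga]}*\phi$ summed over all odd integral ideals. Its density at $c=(\gb,w)$ is
$$\Theta(c)=|c|^{-1}\sum_{\alpha\in\gb^{-1},\ \alpha\equiv1\bmod64\OO_\gp}W(\alpha w).$$
The points $\alpha w$ form a coset of the lattice $64\gb^{-1}w$, of covolume $64^d\sqrt\Delta/|c|$. Let $\gd$ be the different of $F$. Poisson summation gives
$$\big|64^d\sqrt\Delta\,\Theta(c)-1\big|\le\cE(c):=\sum_{0\ne\beta\in\gb(64\gd)^{-1}}|\widehat W(\beta/w)|.$$

Suppose that $|c|\ge\Delta^{0.54}$. Then $|\N w|/\N(\gb(64\gd)^{-1})=64^d\Delta/|c|\le\Delta^{0.47}$. By Lemma~\ref{box}, applied to differences, every unit cube of $\R^d$ contains at most $e^{o(d)}$ of the points $\beta/w$. As $\widehat W_0$ decays rapidly, summing over cubes gives $\cE(c)\le e^{O(d)}$.

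Next, $\cE$ factors through $\cC_0$. We unfold its integral by means of the integral ideal $\gc=64\gd\beta\gb^{-1}$ and the vector $\xi=\beta/w$, for which $|c|=64^d\Delta|\N\xi|/\N\gc$. By Lemma~\ref{zeta}(b),
\begin{align*}
\int_{|c|\ge\Delta^{0.54}}\cE(c)\,dc&\le64^d\int_{\R^d}|\widehat W(\xi)|\ \#\{\gc:\N\gc\le64^d\Delta^{0.46}|\N\xi|\}\,\frac{d\xi}{|\N\xi|}\\
&\le64^d(64^d\Delta^{0.46})^{\sigma_0}\zeta_F(\sigma_0)\Big(\int_\R|\widehat W_0(u)||u|^{\sigma_0-1}du\Big)^d\le\Delta^{0.46+o(1)}.
\end{align*}
Together with the pointwise bound and~\eqref{volume}, this gives
\begin{equation}\label{l2}
V^{-1}\int_{|c|\ge\Delta^{0.54}}\cE(c)^2\,dc\le\Delta^{-0.04+o(1)}.
\end{equation}

Now take Selberg's weights $\lambda_\gk$, supported on the odd squarefree ideals of norm $\le z$. They satisfy $\lambda_\OO=1$ and $|\lambda_\gk|\le1$. If we write $(\sum_{\gk\mid\ga}\lambda_\gk)^2=\sum_{\gk\mid\ga}\omega_\gk$, then $\sum\omega_\gk/\N\gk=1/\Sigma$, where
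$$\Sigma=\sum_{\substack{\gk\text{ odd, squarefree}\\ \N\gk\le z}}\ \prod_{\gl\mid\gk}\frac1{\N\gl-1}\ \ge\ \frac12\sum_{\N\ga\le z}\frac1{\N\ga}\ \gg\ \kappa\log\Delta$$
by Lemma~\ref{zeta}(c). Also $\omega_\gk=0$ for $\N\gk>z^2$, and $\sum|\omega_\gk|\le\Delta^{0.002+o(1)}$.

For every odd $\ga$ we have $\nu(\ga)\ll\N\ga^{-1}\sum_{\gk\mid\ga}\omega_\gk$. So the density of $\nu*\phi$ on $\cC$ is
$$\ll\sum_\gk\frac{\omega_\gk}{\N\gk}\,\Theta(c[\gk]^{-1})\le\frac1{64^d\sqrt\Delta}\Big(\frac1\Sigma+\sum_\gk|\omega_\gk|\,\cE(c[\gk]^{-1})\Big).$$
This density vanishes unless $2^{-d}\Delta^{0.55}\le|c|\le\Delta$, and in that range $|c[\gk]^{-1}|\ge\Delta^{0.54}$. To pass to $\cG$, we integrate over that range against $V\,dN/N$. The first term gives $O(\kappa\log\Delta/\Sigma)=O(1)$. By the Cauchy--Schwarz inequality and~\eqref{l2}, the second gives a function of $L^2$-norm at most $\Delta^{0.002-0.02+o(1)}$. The last assertion follows from Plancherel's formula.
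\end{proof}

Let $\varepsilon=\langle(-1,\dots,-1)\rangle$, and let $I$ be the index in $\cG$ of the subgroup $\cG^2$ of squares. We define three measures $S,U,P$ on $\cG$. Each gives weight $1/\N\gl$ to the primes $\gl$ in a certain set:
$$\begin{array}{ll}
S:&\Delta^{0.07}<\N\gl\le\Delta^{0.08};\\
U:&\Delta^{0.48}<\N\gl\le\Delta^{0.49},\quad\gl\text{ good};\\
P:&\Delta^{0.55}<\N\gl\le\Delta^{0.56},\quad[\gl]\in\varepsilon\cG^2.
\end{array}$$
By Lemma~\ref{zeta}(a), the mass of $S$ tends to $\log(8/7)$. By Lemma~\ref{good}, the primes left out of $U$ have total weight $O(e^{-d/4}\log\Delta)$, so the mass of $U$ tends to $\log(49/48)$.

\begin{lem}\label{primes} We have $I\le2^{d+1}$, and $I\cdot P(\cG)\to\log(56/55)$.
\end{lem}

\begin{proof} The nontrivial characters $\chi$ of $\cG/\cG^2$ correspond to quadratic extensions of $F$ unramified outside $2$. Since $h$ is odd, these are generated by square roots of units of $\OO[1/2]$. So $I\le2^{d+1}$.

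The function $L(s,\chi)$ is one of the abelian factors of the $L$-function of the base change of $\chi$ to $\Q(\zeta_{12d})$. The other factors are holomorphic for $s\ne1$, and $L(1,\chi)\ne0$. By Theorem~\ref{strip}, $L(s,\chi)$ has no zero with $\mathrm{Re}(s)>1-\delta$, where $\delta=10^{-6}$. The finite part of its conductor divides $64$. The explicit formula of~\cite{lo}, whose constants are absolute, therefore gives
$$\sum_{\N\gl\le Y}\chi(\gl)\log\N\gl\ll Y^{1-\delta}(\log\Delta)^{O(1)}\qquad(\Delta^{1/2}\le Y\le\Delta).$$
So the sum of $\chi(\gl)/\N\gl$ over $\Delta^{0.55}<\N\gl\le\Delta^{0.56}$ is $O(\Delta^{-\delta/2})=o(1/I)$. We conclude by orthogonality and Lemma~\ref{zeta}(a).
\end{proof}

\begin{lem}\label{gap} The supremum of $|\widehat S(\chi)\widehat\phi(\chi)|$ over the nontrivial characters $\chi$ of $\cG$ tends to $0$.
\end{lem}

\begin{proof} Otherwise there is $\eta>0$ such that, for infinitely many $n$, some $\chi\ne1$ has $|\widehat S(\chi)\widehat\phi(\chi)|\ge\eta$. Both factors are at most $1$, so both are at least $\eta$. Write $\chi(\langle u\rangle)=\prod u_v^{it_v}$ for positive $u$. By the Riemann--Lebesgue lemma, the $t_v$ are bounded in terms of $\eta$.

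Lemma~\ref{sieve} applies to the eighth convolution power of $S$, and gives $\sum_{\chi'}|\widehat S(\chi')|^{16}|\widehat\phi(\chi')|^2=O(1)$. The group $\Gal(F/\Q)$ acts on $\cG$ and preserves $S$ and $\phi$. So every conjugate of $\chi$ contributes at least $\eta^{16}$ to this sum, and the orbit of $\chi$ has bounded size. Thus $\chi$ is fixed by $\Gal(F/F_j)$, for some $j$ independent of $n$.

The extension $F/F_j$ is cyclic. By Hilbert's Theorem 90 for id\`ele classes and class field theory, there are $2^{n-j}$ unitary Hecke characters $\psi$ of $F_j$ with $\chi=\psi\circ\N_{F/F_j}$, and $L(s,\chi)=\prod_\psi L(s,\psi)$. Each $\psi$ is nontrivial, is trivial on $\R_{>0}$, and has bounded archimedean parameters. It is unramified at the odd primes. At the prime above $2$, it is trivial on the $2^{n-j}$-th powers of the units congruent to $1$ mod $64$. So the finite part of its conductor divides $64d$.

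For $Y\ge\Delta^{0.07}$, this conductor has norm $(\log Y)^{O(1)}$. Over the fixed field $F_j$, the classical prime number theorem for Hecke characters (\cite{mitsui}, \cite[\S\S5.6, 5.10]{ik}) then gives
$$\sum_{\N\ga\le Y}\psi(\ga)\Lambda(\ga)\ll Y\exp(-c\sqrt{\log Y}),$$
with $c>0$ independent of $n$. Exceptional zeros play no role, because $F_j$ has only finitely many quadratic characters unramified outside $2$. There are at most $d\ll\log Y$ characters $\psi$, so the corresponding sum for $\chi$ is $o(Y)$. Partial summation gives $\widehat S(\chi)\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{element}] Let $H_0$ be the density of $P*\phi$. It is supported in $\varepsilon\cG^2$, because $\langle u\rangle$ is a square for positive $u$. Put $H(g)=H_0(\varepsilon g^2)$. The map $g\mapsto\varepsilon g^2$ sends $dg$ to the measure $I\,dg$ on $\varepsilon\cG^2$. By Lemmas~\ref{primes} and~\ref{sieve},
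$$\int H\,dg=I\cdot P(\cG)\gg1,\qquad\|H\|_2^2=I\,\|H_0\|_2^2\ll I\,(I^{-1}+\Delta^{-0.02})\ll1.$$
Let $\check S$ be the image of $S$ under inversion, and put $\mu=U*\check S*\check S*\phi*\phi$. By Parseval's formula and the Cauchy--Schwarz inequality,
$$\Big|\int H\,d\mu-\mu(\cG)\int H\,dg\Big|\le\|H\|_2\,\Big(\sum_\chi|\widehat U(\chi)\widehat S(\chi)\widehat\phi(\chi)|^2\Big)^{1/2}\,\sup_{\chi\ne1}|\widehat S(\chi)\widehat\phi(\chi)|.$$
The middle factor is $O(1)$, by Lemma~\ref{sieve} applied to $U*S$. The last factor is $o(1)$, by Lemma~\ref{gap}. As $\mu(\cG)\gg1$, we get $\int H\,d\mu>0$ for large $n$.

So there are primes $\gq,\gt,\gs_1,\gs_2$, counted by $P,U,S,S$ respectively, and $u_1,u_2,u_3\in[1,2]^d$, such that
$$[\gq]\langle u_1\rangle=\varepsilon\big([\gt\gs^{-1}]\langle u_2u_3\rangle\big)^2\quad\text{in }\cG,\qquad\gs=\gs_1\gs_2.$$
The ideals $\gq,\gs,\gt$ are odd and pairwise coprime, in view of the norms of their prime factors. By the definition of $\cG$, the ideal $\gq\gs^2\gt^{-2}$ has a generator $\alpha\equiv1\bmod64\OO_\gp$ whose image in $\R^d$ is a positive multiple of $-u_1(u_2u_3)^{-2}$.

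Put $x=-\alpha$. It is totally positive, the ratio of any two of its conjugates is at most $32$, and $\N x\le\Delta^{0.56+0.32-0.96}$. Hence $x_v\le32\,\Delta^{-0.08/d}\le32\,d^{-0.08}$, which is at most $1/5$ for large $n$.
\end{proof}

\begin{rem}\rm Without Theorem~\ref{strip}, the argument proves the following. For each $\delta>0$ there is $n_0$ such that the conclusion of Theorem~\ref{main} holds for every $n\ge n_0$ for which the quadratic characters of $F_n$ unramified outside $2$ have $L(s,\chi)\ne0$ in $\mathrm{Re}(s)>1-\delta$.
\end{rem}

\section{\bf A bound for the root discriminants}
The local analysis that Demb\'el\'e~\cite{dem} and Serre~\cite{serre} carried out for $n=3$ applies to our fields as well.

\begin{prop} The field $K$ of Corollary~\ref{cor} has root discriminant $\delta_K<4\delta_F=2^{\,n+3-2^{-n}}$.
\end{prop}

\begin{proof} Let $K_\gP$ be a completion of $K$ above $\gp$, and let $k/F_\gp$ be the unramified extension cut out by the character $\lambda$ of~\eqref{ord}. Its Galois group $C$ has odd order. Every conjugate of $\bar\rho$ under $\Gal(F/\Q)$ satisfies~\eqref{ord} with the same $\lambda$. So $\Gal(K_\gP/k)$ embeds, as a $C$-module, in a sum of copies of $\overline\F_2(\lambda^{-2})$. It is therefore an elementary abelian $2$-group with no trivial constituent.

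The corresponding Kummer group in $k^\times/k^{\times2}$ has no trivial constituent either, so the valuation mod $2$ vanishes on it. Thus every quadratic extension of $k$ in $K_\gP$ is generated by the square root of a unit, and has discriminant dividing $4$. By the conductor-discriminant formula, $d_{K_\gP/k}$ divides $4^{[K_\gP:k]-1}$. Hence $d_{K/F}$ is a proper divisor of $4^{[K:F]}$, and $\delta_K<4\Delta^{1/d}$.
\end{proof}

\end{document}
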